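\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,xspace}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}
\AtEndEnvironment{proof}{\qed}

\newcommand{\agw}{\alpha_{GW}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\prob}{\mathbb P}
\newcommand{\expect}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\R}{\mathbb R}
\newcommand{\mcproblem}{\textsc{Maximum Cut}\xspace}

\begin{document}
\title{Approximating Maximum Cut on General Graphs beyond Goemans-Williamson by a Margin of $n^{-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Approximating Maximum Cut on General Graphs beyond Goemans-Williamson}
\institute{}
\maketitle

\begin{abstract}
We give a randomized polynomial-time algorithm for \mcproblem with approximation ratio $\agw + \exp(-\mathcal O(\sqrt{\log n \log\log n}))$ on every weighted $n$-vertex graph, where $\agw \approx 0.878$ is the Goemans-Williamson ratio.
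The largest margin over $\agw$ that we know of from earlier work is $\widetilde\Omega(1/n)$.
It follows that the hardness of beating $\agw$ by a constant does not extend to any margin $n^{-c}$, unless $\mathrm{NP} \subseteq \mathrm{BPP}$.
The algorithm is a perturbed hyperplane rounding of the degree-4 sum-of-squares relaxation.
Its analysis rests on a structural result: for any unit vectors on any graph, a definite part of the vectors around an average vertex lies in $n^{o(1)}$ dimensions.
We also show that a $d$-dimensional solution of this relaxation can be rounded with margin $\widetilde\Omega(1/d^2)$.
\end{abstract}

\section{Introduction}

In the \mcproblem problem, the input is a graph on $n$ vertices with nonnegative edge weights, and the goal is to split the vertices into two sides so that the weight of the edges between the sides is as large as possible.
This paper asks by how much, as a function of $n$, a polynomial-time algorithm can beat the Goemans-Williamson ratio when nothing is assumed about the graph.

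Goemans and Williamson obtained the ratio $\agw \approx 0.878$ by rounding a semidefinite program (SDP) with a random hyperplane \cite{GW}.
No larger constant is achievable under the Unique Games Conjecture \cite{KKMO,MOO}, and a recent preprint shows that achieving one is NP-hard \cite{OpenAI}.
These results leave room for a ratio $\agw + \varepsilon(n)$ with $\varepsilon(n) \to 0$.
We call $\varepsilon(n)$ the \emph{margin}.
For other problems with a sharp threshold, large margins have long been known.
For example, \textsc{Vertex Cover} can be approximated within $2 - \Omega(1/\sqrt{\log n})$ \cite{Karakostas}, and \textsc{Maximum Acyclic Subgraph} within $\frac12 + \Omega(1/(\log n \log\log n))$ \cite{CMM}.

For \mcproblem, the known margins come from special structure.
Feige, Karpinski, and Langberg obtained margin $\Omega(1/\Delta^4)$ on graphs of maximum degree $\Delta$ \cite{FKL}.
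Hsieh and Kothari improved this to $\widetilde\Omega(1/\Delta^2)$ \cite{HK}, and Buhai et al.\ recently reached $\widetilde\Omega(1/\Delta)$, which is essentially optimal for constant $\Delta$ \cite{Buhai}.
Ahn, DeHaan, Kim, and Lee obtained a constant margin on graphs with many edge-disjoint triangles, and deduced one for interval graphs and split graphs \cite{ADKL}; see also \cite{GLP}.
On a general graph, the best that these results give is $\widetilde\Omega(1/n)$, by taking $\Delta = n-1$.
To our knowledge, it was open whether some inverse polynomial margin $n^{-c}$ is already out of reach.
Our main result shows that none is.

\begin{theorem} \label{thm:main}
    There is a randomized polynomial-time algorithm for \mcproblem on weighted $n$-vertex graphs whose expected approximation ratio is at least
    \[
        \agw + \exp\left(-\mathcal O\big(\sqrt{\log n \log\log n}\big)\right).
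    \]
\end{theorem}

Polynomially many repetitions attain half of this margin with high probability.
Hence, unless $\mathrm{NP} \subseteq \mathrm{BPP}$, there is no $c > 0$ for which approximating \mcproblem within $\agw + n^{-c}$ is NP-hard.
Likewise, no reduction proving hardness of the ratio $\agw + \varepsilon$ can run in time polynomial in both its input size and $1/\varepsilon$.
The theorem is asymptotic, and the constant in the exponent is large.
We do not determine the best possible margin.

The same rounding applies to solutions of small dimension.
Chang, Ghoshal, and Lee round a $d$-dimensional SDP solution that satisfies the triangle inequalities with margin $2^{-\mathcal O(d)}$ \cite{CGL}.
Under the stronger constraints of the degree-4 sum-of-squares relaxation, which still has polynomial size, we make the dependence on $d$ polynomial.

\begin{theorem} \label{thm:lowdim}
    Given a solution of the degree-4 sum-of-squares relaxation whose vertex vectors span $d \geq 2$ dimensions, one can find in polynomial time a cut of expected weight at least $\agw + \Omega(1/(d^2 \log^3 d))$ times the value of the solution.
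\end{theorem}

\begin{table}
\centering
\def\arraystretch{1.5}
\begin{tabular}{|c|c|}
\hline
 & margin over $\agw$ \\ \hline
Degree $\leq \Delta$ graphs & $\widetilde\Omega(1/\Delta)$ \cite{Buhai} \\ \hline
Graphs with $t|E|$ edge-disjoint triangles & $\Omega(t^3)$ \cite{ADKL} \\ \hline
Dimension $d$, triangle inequalities & $2^{-\mathcal O(d)}$ \cite{CGL} \\ \hline
Dimension $d$, degree-4 sum-of-squares & $\boldsymbol{\widetilde\Omega(1/d^2)}$ \\ \hline
General graphs & $\widetilde\Omega(1/n)$ \cite{Buhai}, now $\boldsymbol{\exp(-\mathcal O(\sqrt{\log n\log\log n}))}$ \\ \hline
\end{tabular}
\caption{Some margins achievable in polynomial time. Bold entries are proved here.}
\end{table}

\subsection{Our Techniques}

One step of our proof adapts a perturbation argument of Ahn et al.\ \cite{ADKL}.
Hyperplane rounding is tight only on edges whose angle is $0$ or the critical angle, about $134^\circ$, and a small random perturbation disposes of angle $0$.
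It then suffices to cover the edges with pieces on which the vectors cannot be in their worst-case position.
In \cite{ADKL}, the pieces are triangles.
A general graph may have no triangles, and all of its edges may be critical.
We therefore need pieces that exist in every graph, and a finer description of the worst case.

\subsubsection{Correlation and Dimension Tradeoff.}
Our pieces are distributions on edges, which we call \emph{blocks}.
A block has only $n^{o(1)}$ large singular values, and it keeps an $n^{-o(1)}$ fraction of the weight around its typical vertex.
Lemma~\ref{lem:findblock} finds a block inside every set of edges of constant weight.
The closest earlier results are the decompositions into graphs of low threshold rank of Arora, Barak, and Steurer \cite{ABS} and of Steurer \cite{Steurer}.
We obtain a block in a single step, by maximizing a bilinear form over an $\ell_p$ ball.

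As in the local-to-global arguments of \cite{BRS}, the correlation between adjacent vectors in a block is carried by one subspace of small dimension.
We turn this into a statement about neighborhoods in the original graph.
Suppose that every edge has inner product $-\rho$, and write each neighbor of $v$ as $x_u = -\rho x_v + y_{uv}$.
Theorem~\ref{thm:tradeoff} says that, on average, a part of $y_{uv}$ of squared length nearly $\rho - \rho^2$ lies in a subspace of dimension $n^{o(1)}$ that depends only on $v$.

\subsubsection{Skewness of Neighborhoods.}
A random variable with mean $0$ that never exceeds $c$, and whose variance is larger than $c^2$, has a negative third moment.
Lemma~\ref{lem:edge} is a degree-4 sum-of-squares version of this fact, with $c = 1-\rho$.
At the critical angle we have $\rho \approx 0.689 > \frac12$, and so $\rho - \rho^2 > (1-\rho)^2$.
The low-dimensional parts of the vectors $y_{uv}$ are therefore skewed.
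Because the dimension is small, the average of $y_{uv}^{\otimes 3}$ over the neighbors of $v$ has norm $n^{-o(1)}$.

\subsubsection{Analysis of the Perturbed Goemans-Williamson Algorithm.}
Consider a vertex that is very close to the hyperplane.
Skewness implies that its neighbors are usually split unevenly, so we gain by moving the vertex to the side with less neighbor weight.
This local step is due to Feige, Karpinski, and Langberg \cite{FKL}.
Bounding its gain through odd powers of inner products follows Hsieh and Kothari \cite{HK} and Chang, Ghoshal, and Lee \cite{CGL}.
Their powers grow with the degree or the dimension, while the third power is enough here.

\subsection{Preliminaries}

\subsubsection{Graphs.}
Graphs have no loops and no isolated vertices.
We normalize the weights to a symmetric probability distribution $w(u,v)$ on ordered pairs of adjacent vertices.
We write $w(v) := \sum_u w(u,v)$ and $w(u \mid v) := w(u,v)/w(v)$.
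Expectations under these three distributions are denoted by $\expect_{uv}$, $\expect_v$, and $\expect_{u \mid v}$.
A cut is a vector $s \in \{-1,1\}^V$ of weight $\cut(s) := \expect_{uv}[(1 - s_us_v)/2]$, and $\mc(G) \leq 1$ is the maximum weight of a cut.
Norms of vectors and tensors are Euclidean.
We set $\sign(0) := 1$.

\subsubsection{Pseudoexpectations.}
A \emph{pseudoexpectation} is a linear functional $\pE$ on the polynomials of degree at most $4$ in variables $\{X_v\}_{v \in V}$ such that
\[
    \pE[1] = 1, \qquad \pE[(X_v^2 - 1) q] = 0, \qquad \pE[q^2] \geq 0
\]
for all $v \in V$ and all $q$ of degree at most $2$.
Its value is $\val(\pE) := \expect_{uv} \pE[(1 - X_uX_v)/2]$.
The degree-4 sum-of-squares relaxation maximizes this value.
It is an SDP of polynomial size, and a pseudoexpectation of value at least $\mc(G) - \varepsilon$ can be found in time polynomial in the input size and $\log(1/\varepsilon)$.
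As usual, we ignore the precision of real arithmetic.

The \emph{vertex vectors} of $\pE$ are unit vectors $x_v$ that span $\R^d$, for some $d \leq n$, and satisfy $x_u \cdot x_v = \pE[X_uX_v]$.
Let $\mathcal Q$ be the space of polynomials of degree at most $2$ with inner product $\langle q, q'\rangle := \pE[qq']$, modulo the polynomials of norm $0$.
For $a = \sum_v a_v x_v$, let $\ell_a := \sum_v a_v X_v$, so that $\pE[\ell_a\ell_b] = a \cdot b$.
For every linear form $\ell$ and vertex $v$,
\begin{equation} \label{eq:isometry}
    \|X_v \ell\|_{\mathcal Q}^2 = \pE[\ell^2].
\end{equation}
In particular, if $\pE[\ell^2] = 0$, then the product of $\ell$ with any linear form is $0$ in $\mathcal Q$.
Thus $\ell_a\ell_b \in \mathcal Q$ depends only on the vectors $a$ and $b$, and it is bilinear in them.

\subsubsection{Gaussians.}
Let $r \sim \mathcal N(0,1)^d$, let $a, b$ be unit vectors, and let $H(t) := (t^3 - 3t)/\sqrt 6$ be the third Hermite polynomial.
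We use the following standard facts; see \cite{GW} for the second and \cite[Chapters 3 and 5]{Janson} for the last two.
\begin{enumerate}
    \item[(G1)] $t/2 \leq \prob[|r \cdot a| < t] \leq t$ for $t \in [0,1]$.
    \item[(G2)] $\prob[\sign(r \cdot a) \neq \sign(r \cdot b)] = \arccos(a \cdot b)/\pi \geq \agw (1 - a \cdot b)/2$. Equality holds only when $a \cdot b = 1$ or $a \cdot b = -\rho_c$, where $\rho_c \approx 0.689$.
    \item[(G3)] $\expect[f(r \cdot a) H(r \cdot b)] = (a \cdot b)^3\, \expect[f(r\cdot a)H(r \cdot a)]$ for square-integrable $f$. The last expectation is $1$ for $f = H$ and $-1/\sqrt{3\pi}$ for $f = \sign$.
    \item[(G4)] If $F$ is a polynomial of degree at most $3$ and $q \geq 2$, then $\expect[|F(r)|^q]^{1/q} \leq q^{3/2}\, \expect[F(r)^2]^{1/2}$.
\end{enumerate}

\section{Correlation and Dimension Tradeoff} \label{section:tradeoff}

Throughout this section, $\{x_v\}_{v \in V}$ are arbitrary unit vectors.
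For adjacent $u$ and $v$, define
\[
    \rho_{uv} := -x_u \cdot x_v, \qquad y_{uv} := x_u + \rho_{uv} x_v, \qquad N_v := \expect_{u \mid v}\big[y_{uv} y_{uv}^{\top}\big].
\]
So $y_{uv}$ is the component of $x_u$ orthogonal to $x_v$, and $\|y_{uv}\|^2 = 1 - \rho_{uv}^2$.
Given a threshold $\tau > 0$, let $P_v$ be the orthogonal projection onto the span of the eigenvectors of $N_v$ with eigenvalue at least $\tau$.
Its range is orthogonal to $x_v$ and has dimension at most $1/\tau$.
We call the vectors \emph{$\tau$-flat} if
\[
    \expect_{uv} \|P_v y_{uv}\|^2 \geq \expect_{uv}[\rho_{uv} - \rho_{uv}^2] - 0.01.
\]
Our goal is the following theorem.
For $n \geq 16$, write $L := \sqrt{\ln n \ln\ln n}$, and note that $L \geq 1$.

\begin{theorem} \label{thm:tradeoff}
    On a weighted graph with $n \geq 16$ vertices, every family of unit vectors is $\tau$-flat for $\tau = 10^{-114 L}$.
\end{theorem}

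\subsection{Warmup: Tradeoff for Low-Dimensional Vectors}

If the whole solution has small dimension, the graph plays no role.

\begin{lemma} \label{lem:warmup}
    Every family of unit vectors in $\R^d$ is $\tau$-flat for $\tau = 0.01/d$.
\end{lemma}

\begin{proof}
    The quantity $\expect_{u \mid v}\|(I - P_v) y_{uv}\|^2$ is the sum of the eigenvalues of $N_v$ below $\tau$, so it is at most $d\tau = 0.01$.
    Hence $\expect_{uv}\|P_v y_{uv}\|^2 \geq \expect_{uv}[1 - \rho_{uv}^2] - 0.01$, and we finish with $\rho_{uv} \leq 1$.
\end{proof}

\subsection{Finding a Block}

Fix $\xi := 10^{-6}$ and $K := \xi^{-9L}$.
Let $\mu$ be a probability distribution on ordered pairs $(u,v)$ with $w(u,v) > 0$.
Let $\mu_1$ and $\mu_2$ be the marginals of $u$ and $v$.
Define the operator $T : L^2(\mu_2) \to L^2(\mu_1)$ by $(Tb)(u) := \expect_\mu[b(v) \mid u]$.
Its adjoint $T^*$ is the conditional expectation in the other direction.
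On the support of $\mu$, define the \emph{congestions}
\[
    \kappa_1(u,v) := \frac{\mu(u,v)}{\mu_1(u)\, w(v \mid u)}, \qquad \kappa_2(u,v) := \frac{\mu(u,v)}{\mu_2(v)\, w(u \mid v)}.
\]
We call $\mu$ a \emph{block} if
\begin{enumerate}
    \item $T$ has at most $K$ singular values larger than $\xi$, and \label{cond:rank}
    \item $\prob_\mu[\kappa_1 > K] \leq \xi$ and $\prob_\mu[\kappa_2 > K] \leq \xi$. \label{cond:congestion}
\end{enumerate}

\begin{lemma} \label{lem:findblock}
    If $F$ is a set of ordered pairs with $w(F) \geq \xi$, then some block is supported on $F$.
\end{lemma}

\begin{proof}
    Let $\delta := \frac12\sqrt{\ln\ln n/\ln n} \leq \frac12$ and $p := 2 - \delta$.
    Define a probability distribution on $V$ by $\nu(v) := \frac{w(v)}{2} + \frac{1}{2n}$.
    Among all $f_1, f_2 : V \to \R_{\geq 0}$ of norm $1$ in $L^p(\nu)$, choose a pair that maximizes
    \[
        \Lambda := \sum_{(u,v) \in F} w(u,v) f_1(u) f_2(v).
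    \]
    The constant functions show that $\Lambda \geq \xi$.
    We claim that $\mu(u,v) := w(u,v) f_1(u) f_2(v)/\Lambda$, for $(u,v) \in F$, is a block.

    Since $f_1$ is optimal for $f_2$, it attains equality in H\"older's inequality.
    That is, $\sum_{v : (u,v) \in F} w(u,v) f_2(v) = \Lambda \nu(u) f_1(u)^{p-1}$ for every $u$.
    This gives $\mu_1 = \nu f_1^p$, and in the same way $\mu_2 = \nu f_2^p$.

    We first check Condition~\ref{cond:congestion}.
    Since $w(v) \leq 2\nu(v)$, we have
    \[
        \kappa_1(u,v) \leq \frac{2}{\xi} f_1(u)^{1-p} f_2(v), \qquad \kappa_2(u,v) \leq \frac{2}{\xi} f_1(u) f_2(v)^{1-p}.
    \]
    Since $\nu(v) \geq \frac{1}{2n}$, both $f_1$ and $f_2$ are at most $2n$.
    Using $2\delta \ln n = L$, we find that
    \[
        \kappa_1\kappa_2 \leq 4\xi^{-2} (2n)^{2\delta} \leq 8\xi^{-2} e^{L} \leq \xi K.
    \]
    Thus $\kappa_2 > K$ implies $\kappa_1 < \xi$.
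    The latter event has probability at most $\sum_{u,v} \xi\, \mu_1(u) w(v \mid u) = \xi$ under $\mu$.
    The bound for $\kappa_1$ is symmetric.

    For Condition~\ref{cond:rank}, we show that $T$ is hypercontractive, and then use the usual passage from hypercontractivity to mixing \cite{DS}.
    For any functions $a$ and $b$, the maximality of $\Lambda$ gives
    \[
        \big|\expect_\mu[a(u)b(v)]\big| \leq \|f_1 a\|_{L^p(\nu)} \|f_2 b\|_{L^p(\nu)} = \|a\|_{L^p(\mu_1)} \|b\|_{L^p(\mu_2)}.
    \]
    By duality, $\|Tb\|_{p/(p-1)} \leq \|b\|_p$, where norms are now taken under $\mu_1$ and $\mu_2$.
    For $q \geq p$, Jensen's inequality gives $|Tb|^{q/p} \leq T(|b|^{q/p})$, and therefore
    \[
        \|Tb\|_{q/(1-\delta)} \leq \|b\|_q.
    \]
    The same holds for $T^*$.
    Let $t := \lceil L \rceil$ and $A := (T^*T)^t$.
    Since $(1-\delta)^{-2t} \geq e^{2\delta L} = \ln n$, we obtain $\|Ab\|_q \leq \|b\|_2$ for $q := 2\ln n$.
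    In particular, $|(Ab)(v)| \leq \mu_2(v)^{-1/q} \|b\|_2$ for every $v$ in the support of $\mu_2$.

    Let $\sigma_1, \sigma_2, \ldots$ be the singular values of $T$.
    Computing the Hilbert-Schmidt norm of $A$ row by row,
    \[
        \sum_i \sigma_i^{4t} = \sum_v \mu_2(v) \max_{\|b\|_2 = 1} (Ab)(v)^2 \leq \sum_v \mu_2(v)^{1 - 2/q} \leq n^{2/q} = e.
    \]
    The last inequality is by concavity.
    So at most $e\, \xi^{-4t} \leq \xi^{-9L}$ singular values exceed $\xi$.
\end{proof}

\subsection{From Blocks to Neighborhoods}

Let $\tau := 10^{-114L}$, so that $\tau \leq \xi/K^2$.
Let $\Pi_v := x_vx_v^\top + P_v$.
This is an orthogonal projection, and
\begin{equation} \label{eq:pi}
    \|\Pi_v x_u\|^2 = \rho_{uv}^2 + \|P_v y_{uv}\|^2, \qquad (I - \Pi_v) x_u = (I - P_v) y_{uv}.
\end{equation}
The projections $\Pi_v$ are defined from the whole graph.
The next lemma shows that they nevertheless capture the correlation inside every block.

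\begin{lemma} \label{lem:useblock}
    Every block $\mu$ satisfies
    \[
        \expect_\mu[\rho_{uv}] \leq \frac12 \expect_\mu\big[\|\Pi_v x_u\|^2 + \|\Pi_u x_v\|^2\big] + 4\sqrt\xi.
    \]
\end{lemma}

\begin{proof}
    Let $b_1, \ldots, b_k \in L^2(\mu_2)$, with $k \leq K$, be the singular vectors of $T$ whose singular values exceed $\xi$.
    Let $R$ be the orthogonal projection onto the span of the $k$ vectors $\expect_{\mu_2}[b_i(v) x_v]$.
    Then every coordinate of the map $v \mapsto (I-R)x_v$ is orthogonal to $b_1, \ldots, b_k$.
    Summing over coordinates and using the Cauchy-Schwarz inequality, we get $|\expect_\mu[(I-R)x_u \cdot (I-R)x_v]| \leq \xi$.
    Hence
    \begin{equation} \label{eq:common}
        \expect_\mu[\rho_{uv}] \leq \xi + \frac12\expect_\mu\big[\|Rx_u\|^2 + \|Rx_v\|^2\big].
    \end{equation}

    It remains to replace $R$ by the local projections.
    Let $\epsilon_{uv} := \|R(I - \Pi_v)x_u\| \leq 1$.
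    For every $v$, by \eqref{eq:pi},
    \[
        \expect_{u \mid v}[\epsilon_{uv}^2] = \mathrm{tr}\big(R (I-P_v) N_v (I-P_v)\big) \leq K\tau,
    \]
    because $R$ has rank at most $K$ and $(I-P_v)N_v(I-P_v)$ has no eigenvalue above $\tau$.
    The pairs with $\kappa_2 > K$ have total probability at most $\xi$, and all other pairs have $\mu(u,v) \leq K \mu_2(v) w(u \mid v)$.
    Therefore $\expect_\mu[\epsilon_{uv}^2] \leq \xi + K^2\tau \leq 2\xi$.

    We have $\|Rx_u\| \leq \|\Pi_v x_u\| + \epsilon_{uv}$, and both norms are at most $1$.
    So $\|Rx_u\|^2 \leq \|\Pi_v x_u\|^2 + 2\epsilon_{uv}$, and
    \[
        \expect_\mu\|Rx_u\|^2 \leq \expect_\mu\|\Pi_v x_u\|^2 + 2\sqrt{2\xi}.
    \]
    The same argument with $\kappa_1$ bounds $\expect_\mu\|Rx_v\|^2$.
    Substituting into \eqref{eq:common} and using $\xi + 2\sqrt{2\xi} \leq 4\sqrt\xi$ proves the lemma.
\end{proof}

The two lemmas together give the tradeoff.

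\begin{proof}[Theorem~\ref{thm:tradeoff}]
    Let $F$ be the set of adjacent pairs with $\rho_{uv} > \frac12(\|\Pi_v x_u\|^2 + \|\Pi_u x_v\|^2) + 4\sqrt\xi$.
    By Lemma~\ref{lem:useblock}, no block is supported on $F$.
    By Lemma~\ref{lem:findblock}, it follows that $w(F) < \xi$.
    Since $w$ is symmetric and $\rho_{uv} \leq 1$,
    \[
        \expect_{uv}[\rho_{uv}] \leq \expect_{uv}\|\Pi_v x_u\|^2 + 4\sqrt\xi + \xi \leq \expect_{uv}\|\Pi_v x_u\|^2 + 0.01.
    \]
    By \eqref{eq:pi}, this is the definition of $\tau$-flatness.
\end{proof}

\subsection{No Tradeoff at Larger Thresholds}

The threshold in Theorem~\ref{thm:tradeoff} is optimal up to a factor $\mathcal O(\sqrt{\log\log n})$ in the exponent.
The example is a bilinear version of the short code of Barak et al.\ \cite{shortcode}.

\begin{theorem} \label{thm:tight}
    For every $m \geq 1$, there are unit vectors on a graph with $n = 2^{m^2+1}$ vertices that are not $\tau$-flat for any $\tau > 2^{1 - m/2}$.
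\end{theorem}

\begin{proof}
    The vertices are the pairs $(M, s)$ with $M \in \mathbb F_2^{m \times m}$ and $s \in \{-1,1\}$.
    Join $(M,s)$ to $(M + ab^\top, -s)$ for all nonzero $a, b \in \mathbb F_2^m$, with equal weights.
    Let $x_{(M,s)}$ have coordinates $2^{-m} s (-1)^{i^\top M j}$, indexed by $i, j \in \mathbb F_2^m$.
    Then $x_{(M,s)} \cdot x_{(M',s')} = ss'\, 2^{-\mathrm{rank}(M + M')}$, so every edge has $\rho_{uv} = \frac12$.

    Consider neighbors $u, u'$ of $v$, given by $(a,b)$ and $(a',b')$.
    If $a \neq a'$ and $b \neq b'$, then $ab^\top + a'b'^\top$ has rank $2$, and $y_{uv} \cdot y_{u'v} = \frac14 - \frac14 = 0$.
    Hence
    \[
        \mathrm{tr}(N_v^2) = \expect_{u \mid v}\expect_{u' \mid v}\big[(y_{uv} \cdot y_{u'v})^2\big] \leq \frac{2}{2^m - 1} \leq 2^{2-m} < \tau^2.
    \]
    So $P_v = 0$ for every $v$, while $\rho_{uv} - \rho_{uv}^2 = \frac14$.
\end{proof}

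\section{Skewness of Neighborhoods} \label{section:skew}

From now on, $\{x_v\}_{v \in V}$ are the vertex vectors of a pseudoexpectation $\pE$.
Call an edge \emph{critical} if $\rho_{uv} \in [0.68, 0.70]$.
Let $\chi_{uv}$ be the indicator of this, and let $\beta := \expect_{uv}[1 - \chi_{uv}]$ be the weight of the other edges.
Set $\hat y_{uv} := y_{uv}/\|y_{uv}\|$ on critical edges and $\hat y_{uv} := 0$ elsewhere, and define
\[
    S_v := \expect_{u \mid v}\big[\hat y_{uv}^{\otimes 3}\big].
\]
If the vectors $\hat y_{uv}$ were distributed symmetrically about the origin, then $S_v$ would vanish.
We show that flat solutions are far from this situation.

\begin{theorem} \label{thm:skew}
    If the vertex vectors are $\tau$-flat and $\beta \leq 0.001$, then $\expect_v\|S_v\| \geq \tau/80$.
\end{theorem}

We test $S_v$ against the trilinear form
\[
    \Phi_v(a,b,c) := \pE\big[X_v\, \ell_a\, \ell_{P_v b}\, \ell_{P_v c}\big],
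\]
which we also regard as a tensor in $(\R^d)^{\otimes 3}$.
The first lemma bounds its value on a single edge, and the second bounds its norm.

\begin{lemma} \label{lem:edge}
    For every edge $uv$,
    \[
        \Phi_v(y_{uv}, y_{uv}, y_{uv}) \geq (1 - \rho_{uv})\big(\|P_v y_{uv}\|^2 - (1 - \rho_{uv})^2\big).
    \]
\end{lemma}

\begin{proof}
    Write $c := 1 - \rho_{uv}$, $y := y_{uv}$, and $z := P_v y$, and take $\ell_y = X_u + \rho_{uv}X_v$.
    Modulo the relations $X_u^2 = X_v^2 = 1$, we have $\frac12(X_u + X_v)^2 = 1 + X_uX_v = c + X_v\ell_y$.
    Since $\pE$ is nonnegative on squares of quadratics,
    \begin{align*}
        0 &\leq \tfrac12\, \pE\big[(X_u + X_v)^2 (\ell_z - cX_v)^2\big] \\
        &= \pE\big[(c + X_v\ell_y)(\ell_z^2 - 2cX_v\ell_z + c^2)\big] \\
        &= c\|z\|^2 - 2c^2 (x_v \cdot z) + c^3 + \Phi_v(y,y,y) - 2c (y \cdot z) + c^2 (x_v \cdot y).
    \end{align*}
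    Now $x_v \cdot y = x_v \cdot z = 0$ and $y \cdot z = \|z\|^2$.
    The last line is therefore $\Phi_v(y,y,y) - c\|z\|^2 + c^3$.
\end{proof}

\begin{lemma} \label{lem:norm}
    For every vertex $v$, we have $\|\Phi_v\| \leq 4/\tau$.
\end{lemma}

\begin{proof}
    Let $e_1, \ldots, e_d$ be an orthonormal eigenbasis of $N_v$, in which exactly the first $k$ eigenvalues $\lambda_1, \ldots, \lambda_k$ are at least $\tau$.
    By \eqref{eq:isometry}, the elements $X_v\ell_{e_1}, \ldots, X_v\ell_{e_d}$ are orthonormal in $\mathcal Q$.
    Bessel's inequality gives
    \[
        \|\Phi_v\|^2 = \sum_{i,j \leq k} \sum_{h \leq d} \langle X_v\ell_{e_h}, \ell_{e_i}\ell_{e_j}\rangle^2 \leq \sum_{i,j \leq k} \|\ell_{e_i}\ell_{e_j}\|_{\mathcal Q}^2.
    \]
    For $i \leq k$, let $\phi_i(u) := (y_{uv} \cdot e_i)/\sqrt{\lambda_i}$.
    These functions are orthonormal under $w(\cdot \mid v)$, and $\expect_{u \mid v}[\phi_i(u) y_{uv}] = \sqrt{\lambda_i}\, e_i$.
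    By bilinearity, the following identity holds in $\mathcal Q$:
    \[
        \sqrt{\lambda_i\lambda_j}\, \ell_{e_i}\ell_{e_j} = \expect_{u \mid v}\expect_{u' \mid v}\big[\phi_i(u)\phi_j(u')\, \ell_{y_{uv}}\ell_{y_{u'v}}\big].
    \]
    The functions $\phi_i(u)\phi_j(u')$ are orthonormal as well.
    Applying Bessel's inequality in each coordinate of $\mathcal Q$, we find that
    \[
        \tau^2 \sum_{i,j \leq k} \|\ell_{e_i}\ell_{e_j}\|_{\mathcal Q}^2 \leq \expect_{u \mid v}\expect_{u' \mid v} \|\ell_{y_{uv}}\ell_{y_{u'v}}\|_{\mathcal Q}^2 \leq 16.
    \]
    For the last step, expand $(X_u + \rho_{uv}X_v)(X_{u'} + \rho_{u'v}X_v)$ into four monomials.
    Each has norm $1$ and a coefficient of absolute value at most $1$.
\end{proof}

\begin{proof}[Theorem~\ref{thm:skew}]
    The quantity $\rho_{uv} - \rho_{uv}^2$ is at least $0.21$ on critical edges and at least $-2$ on all edges.
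    Since $\|P_v y_{uv}\| \leq 1$, flatness gives
    \[
        \expect_{uv}\big[\chi_{uv}\|P_v y_{uv}\|^2\big] \geq 0.21(1-\beta) - 2\beta - 0.01 - \beta \geq 0.19.
    \]
    On a critical edge, $1 - \rho_{uv} \in [0.3, 0.32]$ and $\|y_{uv}\|^3 \in [0.364, 0.395]$, so $(1-\rho_{uv})/\|y_{uv}\|^3 \in [0.75, 0.9]$.
    Divide Lemma~\ref{lem:edge} by $\|y_{uv}\|^3$ and sum over the critical edges to get
    \[
        \expect_v \langle \Phi_v, S_v\rangle = \expect_{uv}\big[\Phi_v(\hat y_{uv}, \hat y_{uv}, \hat y_{uv})\big] \geq 0.75 \cdot 0.19 - 0.9 \cdot 0.32^2 > 0.05.
    \]
    By Lemma~\ref{lem:norm}, the left-hand side is at most $\frac{4}{\tau}\, \expect_v\|S_v\|$.
\end{proof}

\section{Analysis of the Perturbed Goemans-Williamson Algorithm} \label{section:rounding}

The algorithm tries two perturbations of a hyperplane cut.
The first adds a little independent noise to every vertex, and it wins when many edges are not critical.
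The second reassigns the vertices near the hyperplane greedily, and it wins in the remaining case.

To set the amount of noise, consider the slack in (G2),
\[
    \psi(\rho) := \frac{\arccos(-\rho)}{\pi} - \agw \frac{1+\rho}{2}.
\]
It is nonnegative on $[-1,1]$ and vanishes only at $-1$ and $\rho_c$.
Moreover, $\psi(\rho)/\sqrt{1+\rho} \to \sqrt 2/\pi$ as $\rho \to -1$.
By compactness, there is an absolute constant $c_0 \in (0,1]$ such that
\begin{equation} \label{eq:slack}
    \psi(\rho) \geq c_0\sqrt{1+\rho} \qquad \text{for all } \rho \in [-1, 0.68] \cup [0.699, 1].
\end{equation}

\begin{algorithm}[H]
\caption{$\textsc{Round}(G, \pE, \tau)$}
\label{alg:round}
\begin{algorithmic}
\State Compute the vertex vectors $\{x_v\}_{v \in V}$ of $\pE$.
\State $\eta \gets 10^{-6}\, \tau/\ln^{3/2}(1/\tau)$ and $\zeta \gets (c_0\eta/2)^2$.
\State Sample $r \sim \mathcal N(0,1)^d$, and $g_v \sim \mathcal N(0,1)$ for each $v \in V$, independently.
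\State $s_v \gets \sign(r \cdot x_v)$ for each $v \in V$, and $B \gets \{v \mid |r \cdot x_v| < \eta\}$.
\For{all $v \in V$}
    \State $s_v' \gets \sign\big(\sqrt{1-\zeta}\; r \cdot x_v + \sqrt\zeta\, g_v\big)$.
    \State $h_v \gets \sum_{u \notin B} w(u \mid v)\, s_u$.
    \State $s_v'' \gets -\sign(h_v)$ if $v \in B$, and $s_v'' \gets s_v$ otherwise.
\EndFor
\State Return the heavier of the cuts $s'$ and $s''$.
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:round} takes polynomial time.
Blocks and projections appear only in its analysis.

\begin{theorem} \label{thm:round}
    If $\tau \leq 0.01$ and the vertex vectors of $\pE$ are $\tau$-flat, then $\textsc{Round}(G, \pE, \tau)$ returns a cut of expected weight at least
    \[
        \agw \cdot \val(\pE) + \zeta = \agw \cdot \val(\pE) + \Omega\left(\frac{\tau^2}{\log^3(1/\tau)}\right).
    \]
\end{theorem}

We assume $\tau \leq 0.01$ for the rest of the section, so that $\eta, \zeta \leq 0.001$.
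The first lemma is a variant of the perturbation argument of \cite{ADKL}.
The noise costs at most $\zeta$ on every edge, but it gains order $\sqrt\zeta$ on an edge of angle $0$.

\begin{lemma} \label{lem:noise}
    If $\beta \geq \eta$, then $\expect[\cut(s')] \geq \agw \cdot \val(\pE) + \zeta$.
\end{lemma}

\begin{proof}
    The cut $s'$ is a hyperplane rounding of unit vectors in which $\rho_{uv}$ is replaced by $\rho'_{uv} := (1-\zeta)\rho_{uv}$.
    So it cuts the edge $uv$ with probability
    \[
        \agw\frac{1 + \rho'_{uv}}{2} + \psi(\rho'_{uv}) \geq \agw\frac{1+\rho_{uv}}{2} - \zeta + \psi(\rho'_{uv}).
    \]
    If $uv$ is not critical, then $\rho'_{uv}$ lies in the range of \eqref{eq:slack}.
    Since $1 + \rho'_{uv} \geq \zeta$, we then have $\psi(\rho'_{uv}) \geq c_0\sqrt\zeta$.
    Averaging over all edges, the gain over $\agw \cdot \val(\pE)$ is at least $c_0\eta\sqrt\zeta - \zeta = \zeta$.
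\end{proof}

We turn to the second perturbation.
For each vertex $v$, define the random variable
\[
    Z_v := \expect_{u \mid v}\big[\chi_{uv}\, \sign(r \cdot y_{uv})\big] \in [-1,1],
\]
which is the imbalance of the critical neighbors of $v$ when the hyperplane passes through $x_v$.
Let $Z := \expect_v \expect_r |Z_v|$.

\begin{lemma} \label{lem:greedy}
    If $\beta \leq \eta$ and $Z \geq 22\eta$, then $\expect[\cut(s'')] \geq \agw \cdot \val(\pE) + \eta^2$.
\end{lemma}

\begin{proof}
    Edges with no endpoint in $B$ are the same in $s$ and $s''$.
    Edges with exactly one endpoint in $B$ change the weight of the cut by $\sum_{v \in B} w(v)(s_v - s_v'')h_v$.
    At worst, we lose all edges inside $B$.
    Thus
    \begin{equation} \label{eq:gain}
        \cut(s'') - \cut(s) \geq \sum_{v \in B} w(v)\Big(s_vh_v + |h_v| - \sum_{u \in B} w(u \mid v)\Big).
    \end{equation}

    Fix $v$.
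    Call a neighbor $u$ \emph{clear} if $uv$ is critical and $|r \cdot y_{uv}| \geq 2\eta$.
    Let $D_v$ be the weight under $w(\cdot \mid v)$ of the neighbors that are not clear.
    Critical edges have $\|y_{uv}\| \geq 0.7$, so (G1) gives $\expect_v\expect_r[D_v] \leq \beta + 3\eta \leq 4\eta$.

    Suppose that $v \in B$.
    Since $r \cdot x_u = r \cdot y_{uv} - \rho_{uv}\, r \cdot x_v$, every clear neighbor $u$ lies outside $B$ and has $s_u = \sign(r \cdot y_{uv})$.
    Hence $|h_v - Z_v| \leq 2D_v$ and $\sum_{u \in B} w(u \mid v) \leq D_v$.
    The term in parentheses in \eqref{eq:gain} is therefore at least $s_vZ_v + |Z_v| - 5D_v$.

    The pair $(Z_v, D_v)$ depends only on the component of $r$ orthogonal to $x_v$, so it is independent of $r \cdot x_v$.
    Also, $\expect_r[Z_v] = 0$.
    The probability $\prob[v \in B]$ is the same for all $v$, and it is at least $\eta/2$ by (G1).
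    Taking expectations in \eqref{eq:gain},
    \[
        \expect[\cut(s'')] - \expect[\cut(s)] \geq \frac{\eta}{2}(Z - 20\eta) \geq \eta^2.
    \]
    Finally, $\expect[\cut(s)] \geq \agw \cdot \val(\pE)$ by (G2).
\end{proof}

It remains to show that skewness produces the required imbalance.

\begin{lemma} \label{lem:imbalance}
    If $\expect_v\|S_v\| \geq \tau/80$, then $Z \geq 22\eta$.
\end{lemma}

\begin{proof}
    Fix $v$, and consider the cubic polynomial $F_v := \expect_{u \mid v}[\chi_{uv} H(r \cdot \hat y_{uv})]$ in $r$.
    Since $\|S_v\|^2 = \expect_{u \mid v}\expect_{u' \mid v}[(\hat y_{uv} \cdot \hat y_{u'v})^3]$, fact (G3) gives
    \[
        \expect_r[F_v^2] = \|S_v\|^2, \qquad \expect_r[Z_vF_v] = -\frac{\|S_v\|^2}{\sqrt{3\pi}}.
    \]
    Let $q := \ln(1/\tau) \geq 4$.
    By H\"older's inequality, the bound $|Z_v| \leq 1$, and (G4),
    \[
        \frac{\|S_v\|^2}{\sqrt{3\pi}} \leq \big(\expect_r|Z_v|\big)^{1 - 1/q}\, \expect_r\big[|F_v|^q\big]^{1/q} \leq \big(\expect_r|Z_v|\big)^{1-1/q}\, q^{3/2}\, \|S_v\|.
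    \]
    So $\|S_v\| \leq \sqrt{3\pi}\, q^{3/2} (\expect_r|Z_v|)^{1-1/q}$.
    Averaging over $v$, and using concavity and $80\sqrt{3\pi} < 250$, we get
    \[
        Z^{1-1/q} \geq a := \frac{\tau}{250\, q^{3/2}}.
    \]
    As $\tau = e^{-q}$ and $q \geq 4$, we have $a^{1/(q-1)} \geq e^{-4/3} \cdot 250^{-1/3} \cdot \frac12 \geq \frac{1}{50}$.
    Therefore $Z \geq a \cdot a^{1/(q-1)} \geq a/50 = 80\eta$.
\end{proof}

\begin{proof}[Theorem~\ref{thm:round}]
    If $\beta \geq \eta$, then Lemma~\ref{lem:noise} gives the bound.
    Otherwise $\beta < \eta \leq 0.001$, and Theorem~\ref{thm:skew} gives $\expect_v\|S_v\| \geq \tau/80$.
    By Lemmas~\ref{lem:imbalance} and~\ref{lem:greedy}, the cut $s''$ then gains at least $\eta^2 \geq \zeta$ over $\agw \cdot \val(\pE)$ in expectation.
\end{proof}

Both results from the introduction now follow.

\begin{proof}[Theorems~\ref{thm:main} and~\ref{thm:lowdim}]
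    For Theorem~\ref{thm:main}, graphs with $n < 16$ are solved by exhaustive search.
    Otherwise, let $\tau := 10^{-114L}$, so that $\zeta = \exp(-\mathcal O(L))$.
    Compute a pseudoexpectation with $\val(\pE) \geq \mc(G) - \zeta/2$.
    Its vertex vectors are $\tau$-flat by Theorem~\ref{thm:tradeoff}.
    By Theorem~\ref{thm:round} and $\mc(G) \leq 1$, the expected weight of $\textsc{Round}(G, \pE, \tau)$ is at least $(\agw + \zeta/2) \cdot \mc(G)$.

    For Theorem~\ref{thm:lowdim}, let $\tau := 0.01/d$.
    The vertex vectors are $\tau$-flat by Lemma~\ref{lem:warmup}, and Theorem~\ref{thm:round} gives the claim because $\val(\pE) \leq 1$.
\end{proof}

We do not know whether a margin of $1/\mathrm{polylog}(n)$ is achievable in polynomial time.
By Theorem~\ref{thm:tight}, it cannot be reached just by raising the threshold in Theorem~\ref{thm:tradeoff}.

\end{document}
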